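\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathfrak X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\data}{\texttt{data}}
\newcommand{\dx}{\,dx}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diver}{div}

\title[Nonuniformly elliptic systems with H\"older coefficients]{Gradient bounds for nonuniformly elliptic systems with H\"older coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove local Lipschitz regularity for vector-valued minimizers of radial, nonuniformly elliptic integrals with coefficients in $C^{0,\alpha}$ and forcing term in $L(n,1)$. For $(p,q)$-growth we need $q/p\le 1+\alpha/n$, equality included, or else $q<p+\alpha$ with $q$ below the Sobolev exponent. No upper bound on the ellipticity ratio is imposed. Integrals with exponential and iterated exponential growth are covered for every $\alpha>0$. In the plane the forcing term may lie in $L^2(\log L)^{\mathfrak a}$ for any $\mathfrak a>1$, which is the optimal range.
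\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns gradient bounds for minimizers of
\begin{equation}\label{F}
\mathcal F(w;\Omega):=\int_\Omega[F(x,|Dw|)-f\cdot w]\dx,\qquad F(x,t):=\int_0^tA(x,\tau)\,d\tau,
\end{equation}
where $\Omega\subset\R^n$ is bounded and open, $w\colon\Omega\to\R^N$, $n\ge2$ and $N\ge1$. The function $A\colon\Omega\times[0,\infty)\to[0,\infty)$ is continuous. For some $p>1$, $\kappa\in[0,1]$, $0<\nu\le L$ and all $x\in\Omega$, it satisfies
\begin{equation}\label{A}
\begin{cases}
A(x,0)=0,\quad \nu\le A(x,1)\le L,\quad A(x,\cdot)\ \text{is non-decreasing},\\[3pt]
t\mapsto \dfrac{A(x,t)}{(t^2+\kappa^2)^{(p-2)/2}\,t}\ \ \text{is non-decreasing on }[1,\infty).
\end{cases}
\end{equation}
For the forcing term we assume
\begin{equation}\label{X}
|f|\in\X(\Omega):=\begin{cases}L(n,1)(\Omega)&\text{if }n>2,\\ L^2(\log L)^{\mathfrak a}(\Omega),\ \ \mathfrak a>1,&\text{if }n=2.\end{cases}
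\end{equation}

\begin{definition}
A map $u\in W^{1,1}_\loc(\Omega;\R^N)$ is a \emph{minimizer} of $\mathcal F$ if $F(\cdot,|Du|)\in L^1_\loc(\Omega)$ and $\mathcal F(u;U)\le\mathcal F(u+\varphi;U)$ for all open $U\Subset\Omega$ and all $\varphi\in W^{1,1}_0(U;\R^N)$.
\end{definition}

\noindent\textbf{Problem.} \emph{Does H\"older continuity of $x\mapsto A(x,\cdot)$, together with \eqref{X}, force minimizers to be locally Lipschitz, and for which growth rates of $A$?}

\medskip
For the $p$-Laplace system, Dini continuous coefficients and $f\in L(n,1)$ suffice \cite{KM}; see \cite{CM} for global estimates. The condition on $f$ is already optimal for the Laplacian \cite{Ci}. Beck \& Mingione \cite{BM} extended it to autonomous nonuniformly elliptic integrals, with $\mathfrak a>2$ in the plane.

Our starting point is the nonautonomous theory of De Filippis \& Mingione \cite{DM}. In addition to \eqref{A}, their theorem for polynomial growth \cite[Section 1.1]{DM} assumes that the eigenvalues of the Hessian of $z\mapsto F(x,|z|)$ lie between multiples of $|z|^{p-2}$ and $|z|^{q-2}$ for large $|z|$. It also assumes a bound $|\partial_xA|\lesssim h(x)(1+t)^{q-1}$ with $h\in L^d$, $d>n$. Minimizers are then locally Lipschitz if \eqref{X} holds with $\mathfrak a>2$ and
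\begin{equation}\label{old}
\frac qp<1+\min\Big\{\frac1n-\frac1d,\ \mathfrak m_p\Big\}.
\end{equation}
The number $\mathfrak m_p$ tends to zero as $p\to1$; it can be omitted if $p\ge2$ or $f\equiv0$. The same paper treats exponential growth with coefficients in $W^{1,d}$.

Later work has gone in three directions.
\begin{itemize}
\item \emph{Sobolev coefficients.} Eleuteri, Marcellini, Mascolo \& Passarelli di Napoli \cite{EMMP} reached $q/p=1+1/n-1/d$ for $f\equiv0$, at the price of a logarithmic improvement of $h\in L^d$. An Orlicz version is in \cite{EP}; both papers build on \cite{EMM}.
\item \emph{H\"older coefficients.} De Filippis \& Mingione \cite{DM23,DM25} proved Schauder estimates for scalar minimizers, eventually under the strict bound $q/p<1+\alpha/n$. Systems with nearly linear growth are treated in \cite{DDH}. Equality in this bound, and the bound $q<p+\alpha$ for bounded minimizers, are known for pointwise uniformly elliptic structures such as the double phase integral \cite{BCM,CoM,HO}.
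\item \emph{No bound on the ellipticity ratio.} Ok \cite{Ok} recently obtained Lipschitz estimates without such a bound for autonomous, homogeneous systems with a doubling integrand.
\end{itemize}

\subsection{Polynomial growth}
Let $\alpha\in(0,1]$ and assume, for $x,y\in\Omega$ and $t\ge0$,
\begin{equation}\label{pq}
\begin{cases}
A(x,t)\le L(1+t)^{s-1},\\
|A(x,t)-A(y,t)|\le L|x-y|^\alpha(1+t)^{q-1},\\
p\le q\le s<\infty,\qquad 1/p-1/s<1/n .
\end{cases}
\end{equation}
Ordinary $(p,q)$-growth is the case $s=q$. The last inequality is then automatic when $q/p\le1+\alpha/n$.

\begin{theorem}\label{T1}
Let $u$ be a minimizer of \eqref{F} under \eqref{A}, \eqref{X} and \eqref{pq}. If
\begin{equation}\label{gap}
\frac qp\le1+\frac\alpha n\qquad\text{or}\qquad q<p+\alpha,
\end{equation}
then $Du\in L^\infty_\loc(\Omega;\R^{N\times n})$. In the first case there are $\eps_0,c,\theta>0$, depending only on $n,N,p,q,s,\nu,L,\alpha,\mathfrak a$, such that
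\begin{equation}\label{est}
\|Du\|_{L^\infty(B_{R/2})}\le c\big(R^{-1}+\|f\|_{\X(B_R)}\big)^\theta
\end{equation}
for every ball $B_R\Subset\Omega$ with $R\le1$ and $\|Du\|_{L^p(B_R)}\le\eps_0$.
\end{theorem}

By Morrey's embedding, the hypotheses of \cite[Section 1.1]{DM} locally imply \eqref{pq} with $s=q$ and $\alpha=1-n/d$. Theorem \ref{T1} therefore contains the Lipschitz regularity results of that section, and improves them as follows.
\begin{itemize}
\item The coefficients need not be weakly differentiable.
\item The restriction involving $\mathfrak m_p$ disappears, and equality is allowed in the remaining bound. For $p<n$, the second condition in \eqref{gap} goes beyond that bound.
\item Neither an upper bound on the Hessian nor a doubling condition is needed. For example, $A(x,t)=t^{p-1}[1+\mathfrak c(x)\Gamma(t)]$ is admissible for $0\le\mathfrak c\in C^{0,\alpha}$ and \emph{any} continuous non-decreasing $\Gamma$ with $0\le\Gamma(t)\le(1+t)^{q-p}$.
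\item In the plane, $\mathfrak a>2$ is lowered to $\mathfrak a>1$.
\end{itemize}

The number $1+\alpha/n$ cannot be increased uniformly in $p$, by the counterexamples in \cite{ELM,FMM}. For each $p\le n$, the Lavrentiev phenomenon can occur as soon as $q>p+\alpha$ \cite{BDS}. The value $\mathfrak a=1$ is not admissible either. Indeed, near the origin of $\R^2$ the function $x_1|x|^{-2}[\log(1/|x|)\log\log(1/|x|)]^{-1}$ belongs to $L^2\log L$, and its logarithmic potential has unbounded gradient.

\subsection{Fast growth}
Here we replace \eqref{pq} by
\begin{equation}\label{fast}
\begin{cases}
|A(x,t)^{-\sigma}-A(y,\tau)^{-\sigma}|\le L\big(|x-y|^\alpha+|\log(t/\tau)|\big)&\text{for }t,\tau\ge1,\\
|A(x,t)-A(y,t)|\le L|x-y|^\alpha&\text{for }t\le1.
\end{cases}
\end{equation}
The first line says that $\log A$ is H\"older in $x$ and Lipschitz in $\log t$, with constants that may grow like $A^\sigma$.

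\begin{theorem}\label{T2}
Let $u$ be a minimizer of \eqref{F} under \eqref{A} and \eqref{X}. If \eqref{fast} holds for some $0<\sigma<\alpha/(512n^2)$, then $Du\in L^\infty_\loc(\Omega;\R^{N\times n})$.
\end{theorem}

The main examples are given by
\[
\mathbf e_0(x,t):=\exp\big(\mathfrak c_0(x)t^{p_0(x)}\big),\qquad \mathbf e_{i+1}(x,t):=\exp\big(\mathfrak c_{i+1}(x)\mathbf e_i(x,t)^{p_{i+1}(x)}\big).
\]

\begin{theorem}\label{T3}
Let $\mathfrak c,\mathfrak c_0,\dots,\mathfrak c_k,p_0,\dots,p_k\in C^{0,\alpha}(\overline\Omega)$ be positive, with $\min p_0>1$, and let $f$ satisfy \eqref{X}. Then every minimizer of
\[
w\mapsto\int_\Omega[\mathfrak c(x)\mathbf e_k(x,|Dw|)-f\cdot w]\dx
\]
is locally Lipschitz continuous.
\end{theorem}

In \cite[Section 1.2]{DM} this is proved for coefficients in $W^{1,d}$, $d>n$. We know of no earlier gradient bound at exponential growth with merely H\"older coefficients, even for $N=1$ and $f\equiv0$.

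\subsection{Method, scope and organization}
All three theorems come from one $\eps$-regularity result, Theorem \ref{G}. Suppose the integral of $|Du|A(x,|Du|)$ over $\{|Du|>1\}$ is small. Then $|Du|$ barely exceeds $1$ at the centre of the ball, \emph{even if $A(x,t)$ is only measurable in $x$ for $t>3$}. To prove this, we show that a slight increase of the level improves the integral from $\mu$ to $\mu^{1+\beta}$. For Theorem \ref{T1} we apply the result at a gradient level where $A(x_0,\cdot)$ happens to be doubling. Such levels always exist, and no information on the other levels is needed.

Several tools are borrowed. We use the Lipschitz truncation of \cite{AF}, and a choice of annulus as in \cite{FM}. The Caccioppoli inequality of Lemma \ref{cacc} does not involve the second derivative of the integrand; an inequality with this feature was found by Ok \cite{Ok} for homogeneous systems. Rearrangement estimates for the gradient go back to \cite{CM}. The relation between radius and gradient level used for Theorem \ref{T1} is the one familiar from \cite{BCM,CoM,HO}. The truncation of integrands and the final convexity argument for Theorem \ref{T2} follow \cite{BM,DM}.

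We use the radial structure and the monotonicity in \eqref{A} throughout, as does \cite{DM}. The papers \cite{DM25,EMMP,EP} do not need this monotonicity, and \cite{DM25} also covers non-radial scalar integrands. Theorems \ref{T1}--\ref{T3} cover all the nonuniformly elliptic models of \cite[Sections 1.1--1.2]{DM}, but not every integrand allowed by the abstract conditions of \cite[Section 4]{DM}. We do not settle the case $q=p+\alpha$ for $p<n$, nor the case $f\in L(2,1)$ in the plane.

Sections \ref{s2} and \ref{s3} contain notation and preliminaries. Theorem \ref{G} is stated in Section \ref{s4}. Sections \ref{s5} and \ref{s6} construct and estimate the comparison problems, and Section \ref{s7} proves Theorem \ref{G}. Theorems \ref{T1}--\ref{T3} are derived in Section \ref{s8}. Section \ref{s9} justifies the use of the Euler--Lagrange system.

\section{Basic notation}\label{s2}
Constants $c\ge1$ may change from line to line. We write $s'=s/(s-1)$, and $\sup$ means essential supremum. Forcing terms are extended by zero outside their domain. We set
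\[
\cA(x,z):=A(x,|z|)\frac z{|z|},\qquad \cA(x,0):=0,\qquad W(x,t):=tA(x,t).
\]
When a minimizer $u$ is fixed, $A$, $W$ and $\cA$ without arguments are evaluated along $u$.

The middle factor $(t^2+\kappa^2)^{(p-2)/2}t$ in \eqref{A} is comparable to $t^{p-1}$ on $[1,\infty)$, and its derivative in logarithmic variables is at least $\lambda:=\min\{1,p-1\}$. Hence \eqref{A} implies
\begin{equation}\label{low}
A(x,t)\ge A(x,\tau)\max\big\{(t/\tau)^\lambda,\ c^{-1}(t/\tau)^{p-1}\big\}\qquad\text{for }t\ge\tau\ge1.
\end{equation}

\section{Function spaces and iteration lemmas}\label{s3}
We use $\|g\|_{L(n,1)}=\int_0^\infty|\{|g|>y\}|^{1/n}dy$, and the Luxemburg norm on $L^2(\log L)^{\mathfrak a}$. For $g\in L^2(\R^n)$ put
\[
\omega_g(m):=\sup_{|E|\le m}\|g\|_{L^2(E)}.
\]
Then $\omega_g(2m)\le2\omega_g(m)$, and $\omega_g$ does not increase when $g$ is restricted or mollified. For $0<m\le1/4$ define
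\begin{align*}
[g]&:=\int_0^\infty y^{\frac1n-\frac32}\omega_g(y)\,dy,&\Pi_g(m)&:=\int_{m^2}^my^{\frac1n-\frac32}\omega_g(y)\,dy&&\text{if }n>2,\\
[g]&:=\sup_{0<y\le1}\omega_g(y)\log^{\mathfrak a/2}(e/y),&\Pi_g(m)&:=\omega_g(m)\log^{1/2}(e/m)&&\text{if }n=2.
\end{align*}
In both cases $\Pi_g(m)\le[g]$.

\begin{lemma}\label{spaces}
\begin{enumerate}
\item[(i)] $[g]\le c\|g\|_{\X}$ and $\|g\|_{L^n(B_2)}\le c[g]$.
\item[(ii)] If $r\le1$ and $g_r(x):=rg(x_0+rx)$, then $[g_r]\le[g]$ and $\Pi_{g_r}(m)\le\Pi_g(r^nm)$.
\item[(iii)] If $m_0\le1/4$ and $0<m_{j+1}\le m_j^{1+\tau}$ for some $\tau>0$, then $\sum_j\Pi_g(m_j)\le c(\tau)[g]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $n>2$. The layer cake formula and Minkowski's inequality give $\omega_g(m)\le\int_0^\infty\min\{m,|\{|g|>y\}|\}^{1/2}dy$. Moreover $\int_0^\infty m^{1/n-3/2}\min\{m,M\}^{1/2}dm=cM^{1/n}$, which proves the first bound. The decreasing rearrangement satisfies $g^*(m)\le m^{-1/2}\omega_g(m)$, so $\|g\|_{L^n}\le c\|g\|_{L(n,1)}\le c[g]$.

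Let $n=2$ and $\|g\|_\X=1$. Splitting at the height $m^{-1/4}$ gives $\omega_g(m)^2\le m^{1/2}+\log^{-\mathfrak a}(e+m^{-1/4})$, which is the first bound. The second is immediate.

(ii) This follows from $\omega_{g_r}(m)=r^{1-n/2}\omega_g(r^nm)$.

(iii) For $n>2$ the intervals $[m_j^2,m_j]$ have bounded overlap. For $n=2$ we have $\Pi_g(m_j)\le[g]\log^{(1-\mathfrak a)/2}(1/m_j)$ and $\log(1/m_j)\ge(1+\tau)^j$.
\end{proof}

The next lemma is \cite[Lemma 6.1]{Gi}.

\begin{lemma}\label{iter}
Let $Y\ge0$ be bounded on $[r_1,r_2]$. If $Y(r')\le\frac12Y(r)+a_1(r-r')^{-b}+a_2$ whenever $r_1\le r'<r\le r_2$, then $Y(r_1)\le c(b)[a_1(r_2-r_1)^{-b}+a_2]$.
\end{lemma}

\section{Assumptions and a general result}\label{s4}

\subsection{Structural assumptions}
In this section $A$ is only required to be measurable in $x$. For every $x$ in an open set $U$ we assume
\begin{equation}\label{N}
\begin{cases}
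A(x,\cdot)\ \text{is continuous and non-decreasing},\quad A(x,0)=0,\\
t\mapsto A(x,t)/t^\lambda\ \text{is non-decreasing on }[1,\infty),\\
K^{-1}t^{p-1}\le A(x,t)\le Kt^{s-1}\quad\text{for }t\ge1,
\end{cases}
\end{equation}
where
\begin{equation}\label{Nexp}
0<\lambda\le1,\qquad 1<p\le s,\qquad s\ge n',\qquad 1/p-1/s\le1/n.
\end{equation}
Up to the end of Section \ref{s7}, constants depend only on $\data:=(n,N,p,s,\lambda,K,\alpha,\mathfrak a)$ unless stated otherwise.

For $t\ge1$ we have $A^{s'}=A\cdot A^{1/(s-1)}\le cW$. Hence, for all $t,y\ge0$ and $\eps\in(0,1)$,
\begin{equation}\label{young}
A(x,t)^{s'}\le c[1+W(x,t)],\qquad A(x,t)y\le\eps W(x,t)+c(\eps)(y+y^s).
\end{equation}
Put $\mathcal D(x;t,\tau):=[A(x,t)-A(x,\tau)](t-\tau)\ge0$. The Cauchy--Schwarz inequality, and the bound $1-y^\lambda\ge\lambda(1-y)$ on $[0,1]$, give
\begin{equation}\label{mono}
\begin{cases}
[\cA(x,z_1)-\cA(x,z_2)]\cdot(z_1-z_2)\ge\mathcal D(x;|z_1|,|z_2|),\\
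\mathcal D(x;t,\tau)\ge\lambda(1-\ell/t)^2W(x,t)\quad\text{if }\max\{1,\tau\}\le\ell\le t.
\end{cases}
\end{equation}

Since $F$ need not be doubling, the Euler--Lagrange system requires some care. The following lemma is proved in Section \ref{s9}.

\begin{lemma}\label{EL}
Let $u$ be a minimizer in $U$ under \eqref{N}--\eqref{Nexp}, with $f\in L^n(U)$. Let $\eta\in C_c^\infty(U;[0,1])$ and $\zeta:=\eta^s$. Then $W\in L^1_\loc(U)$, and:
\begin{enumerate}
\item[(a)] $\int\cA\cdot D\psi\dx=\int f\cdot\psi\dx$ for all compactly supported $\psi\in W^{1,s}(U;\R^N)$;
\item[(b)] $\int\cA\cdot D(\zeta u)\dx\le\int f\cdot\zeta u\dx$;
\item[(c)] $\int\zeta W\dx\le c\int(|u||D\eta|+|u|^s|D\eta|^s+\zeta|f||u|)\dx$;
\item[(d)] if $1/p-1/s<1/n$, then $u\in L^m_\loc(U;\R^N)$ for every $m<\infty$.
\end{enumerate}
\end{lemma}

\subsection{The general result}
We fix $\beta:=1/(32n)$.

\begin{theorem}\label{G}
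There is $\mu_*\equiv\mu_*(\data)>0$ with the following property. Let $u$ be a minimizer in $B_1=B_1(0)$ under \eqref{N}--\eqref{Nexp}. Suppose that $0<\mu\le\mu_*$, $[f]\le\mu_*$, and
\begin{equation}\label{small}
\begin{cases}
\displaystyle\int_{B_1\cap\{|Du|>1\}}W\dx\le\mu,\\[8pt]
|A(x,t)-A(0,t)|\le\mu^2|x|^\alpha\quad\text{for }x\in B_1,\ t\le3.
\end{cases}
\end{equation}
If $0$ is a Lebesgue point of $Du$, then
\[
|Du(0)|\le1+c\mu^\beta+c[f]\le2 .
\]
\end{theorem}

\section{Approximation of integrands}\label{s5}

\subsection{The frozen integrand}
Let $A$ satisfy \eqref{N} on $B_1$ and put $S:=\max\{s,2\}$.

\begin{lemma}\label{frozen}
For every $\mu\in(0,1)$ there is $\bar A\in C^\infty[0,\infty)$, linear near $0$ and with $\bar A'>0$, such that
\begin{equation}\label{bar}
\begin{cases}
|\bar A(t)-A(0,t)|\le\mu^2&\text{for }t\le3,\\
t\bar A'(t)\ge\lambda\bar A(t),\quad c^{-1}t^{S-1}\le\bar A(t)\le ct^{S-1}&\text{for }t\ge1.
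\end{cases}
\end{equation}
Moreover, $\bar A'(t)$ and $\bar A(t)/t$ are comparable to $(1+t)^{S-2}$, with constants that may depend on $\mu$ and $A$.
\end{lemma}

\begin{proof}
Let $A_1(t):=A(0,\min\{t,3\})\max\{1,t/3\}^{S-1}$. For $0<\theta<1/(2K)$, take a mollifier $\chi_\theta$ supported in $(0,\theta)$ and set
\[
\bar A(t):=\theta t+\int(A_1(te^y)-\theta)_+\,\chi_\theta(y)\,dy .
\]
The integral is smooth and non-decreasing in $t$, and it vanishes near $0$. For $t\ge3$ it has the form $c_1t^{S-1}-\theta$. On $[1,\infty)$ we have $A_1-\theta\ge A_1/2$, and both $(A_1-\theta)/t^\lambda$ and $t/t^\lambda$ are non-decreasing. Finally, $\bar A\to A(0,\cdot)$ uniformly on $[0,3]$ as $\theta\to0$.
\end{proof}

Write $\bar\cA(z):=\bar A(|z|)z/|z|$. The inequalities \eqref{mono} also hold for $\bar A$. Given a Lipschitz map $w$, a bounded $g$ and $\rho\le1$, the direct method yields $v$ with
\begin{equation}\label{v}
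-\diver\bar\cA(Dv)=g\ \text{ in }B_\rho,\qquad v\in w+W_0^{1,S}(B_\rho;\R^N).
\end{equation}
We use the following known fact; see \cite[Section 12]{DM}. For a radial integrand whose Hessian is comparable to $(1+|z|^2)^{(S-2)/2}$ times the identity, minimizers with bounded forcing term belong to $W^{1,\infty}_\loc\cap W^{2,2}_\loc$. It applies to $v$, and we use it only qualitatively.

\subsection{Truncation at fast growth}\label{trunc}
Suppose \eqref{A} holds with $\kappa=0$, together with \eqref{fast}. For $b\ge1$ set
\[
A^b(x,t):=A(x,\min\{t,b\})\max\{1,t/b\}^{p-1}.
\]
Then $A^b\uparrow A$ as $b\to\infty$. Each $A^b$ satisfies \eqref{A} and \eqref{fast} with constants independent of $b$. Indeed, for $t\ge1$, $(A^b)^{-\sigma}$ is the product of two uniformly bounded functions that are H\"older in $x$ and Lipschitz in $\log t$.

On a ball $B\Subset\Omega$ the function $A$ is bounded for $t\le b$. So $A^b$ also satisfies \eqref{pq} on $B$ with $q=s=p$, with a constant depending on $b$.

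\section{A priori estimates}\label{s6}
In this section $v$ solves \eqref{v} and $V:=|Dv|$. The constants do not depend on any upper bound for $\bar A'$.

\subsection{A Caccioppoli inequality}

\begin{lemma}\label{cacc}
Let $\eta\in C_c^\infty(B_\rho;[0,1])$ and $\ell\ge1$. Suppose that $V\le Y\le\Theta\ell$ on $\supp\eta$. Then, with $c\equiv c(\data,\Theta)$,
\[
\int|D(\eta(V-\ell)_+)|^2\dx\le cY^2\int_{\supp\eta\,\cap\{V>\ell\}}\big(|D\eta|^2+|D^2\eta|+|g|^2\big)\dx .
\]
\end{lemma}

\begin{proof}
Put $b(t):=\bar A(t)/t$, $\phi:=(V-\ell)_+$ and $P_{ij}:=D_iv\cdot D_jv/\max\{1,V\}^2$. All integrals below extend over $\{V>\ell\}$, and $b,b',\bar A,\bar A'$ are evaluated at $V$. On this set
\[
0\le P\le I,\qquad |DP|\le c|D^2v|/V,\qquad |DV|\le|D^2v|,\qquad Vb'\ge(\lambda-1)b .
\]
Differentiate \eqref{v} in $x_j$, test with $\eta^2\phi D_jv$, and sum over $j$. This gives
\[
\mathrm I+\mathrm{II}+\mathrm{III}=-\sum_j\int g\cdot D_j(\eta^2\phi D_jv)\dx,
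\]
where
\begin{align*}
\mathrm I&=\int\eta^2\phi\,\big[b|D^2v|^2+Vb'|DV|^2\big]\dx\ \ge\ \lambda\int\eta^2\phi\, b|D^2v|^2\dx,\\
\mathrm{II}&=\int\eta^2\big[\bar A|DV|^2+V^2b'\,PDV\cdot DV\big]\dx\ \ge\ \lambda\int\eta^2\bar A|DV|^2\dx,\\
\mathrm{III}&=\int\phi\,\big[\bar A\,(I-P)DV+V\bar A'\,PDV\big]\cdot D\eta^2\dx .
\end{align*}
To remove $\bar A'$ from $\mathrm{III}$, let $\Psi(t):=\int_0^t(\tau-\ell)_+\tau\bar A'(\tau)\,d\tau$. Since $\bar A'>0$, we have $0\le\Psi(V)\le\phi V\bar A$. Integrating by parts,
\[
\int\phi V\bar A'\,PDV\cdot D\eta^2\dx=-\int\Psi(V)\diver(PD\eta^2)\dx .
\]
Young's inequality now gives
\begin{align*}
|\mathrm{III}|&\le c\int\phi\bar A\,\big[\eta|D\eta||D^2v|+V(|D\eta|^2+|D^2\eta|)\big]\dx\\
&\le\tfrac14\mathrm I+c\int\phi V\bar A\,(|D\eta|^2+|D^2\eta|)\dx .
\end{align*}
The term containing $g$ is at most
\begin{multline*}
c\int|g|\big[\eta^2\phi|D^2v|+\eta^2V|DV|+\eta\phi V|D\eta|\big]\dx\\
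\le\tfrac14(\mathrm I+\mathrm{II})+c\int\Big[\phi V\bar A|D\eta|^2+\eta^2\frac{V^2}{\bar A}|g|^2\Big]\dx .
\end{multline*}
Absorb $\mathrm I$ and $\mathrm{II}$. On the domain of integration $\bar A$ is comparable to $\ell^{S-1}\ge1$, and $\phi\le V\le Y$. Dividing by $\ell^{S-1}$ proves the lemma.
\end{proof}

\subsection{Decay of level sets}

\begin{lemma}\label{dg}
Let $0<r'<r<\rho$ and $\ell\ge1$. Suppose that $V\le Y\le\Theta\ell$ in $B_r$ and $|B_r\cap\{V>\ell\}|\le m$, where $0<m\le1/4$. Then, with $c\equiv c(\data,\Theta)$,
\begin{gather}
\Big|B_{r'}\cap\Big\{V>\ell+cY\Big(\frac{m^{1/(2n)}}{r-r'}+\Pi_g(m)\Big)\Big\}\Big|\le m^2,\label{dg1}\\
\sup_{B_{r'}}V\le\ell+cY\Big(\frac{m^{1/(2n)}}{r-r'}+[g]\Big).\label{dg2}
\end{gather}
\end{lemma}

\begin{proof}
Suppose $r_1<r_2\le r$, $\ell_1\ge\ell$ and $|B_{r_2}\cap\{V>\ell_1\}|\le m_1$. Lemma \ref{cacc} and Sobolev's inequality give, for $h>0$,
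\begin{equation}\label{step}
h\,|B_{r_1}\cap\{V>\ell_1+h\}|^{1/\varrho}\le c_\varrho Y\Big(\frac{m_1^{1/2}}{r_2-r_1}+\omega_g(m_1)\Big).
\end{equation}
If $n>2$, then $\varrho=2n/(n-2)$. If $n=2$, then $\varrho\ge2$ is arbitrary and $c_\varrho=c\sqrt\varrho$ by Trudinger's inequality.

For $n=2$ take $m_1=m$, $\varrho=2\log(e/m)$, and $h$ equal to $e$ times the right-hand side of \eqref{step}. The new measure is at most $e^{-\varrho}\le m^2$. This is \eqref{dg1}.

For $n>2$ put $m_i:=2^{-i}m$. Use radii whose successive differences are comparable to $(r-r')/(i+1)^2$. By \eqref{step}, the bound $m_i$ on the measure improves to $m_{i+1}$ if the level is raised by
\[
cY\Big(\frac{(i+1)^2m_i^{1/n}}{r-r'}+m_i^{\frac1n-\frac12}\omega_g(m_i)\Big).
\]
Sum over the indices $i$ with $m_i>m^2$. Since $\omega_g$ is doubling and $m\le1/4$, the second terms add up to at most $c\Pi_g(m)$. This gives \eqref{dg1}.

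To obtain \eqref{dg2}, iterate \eqref{dg1} along $m,m^2,m^4,\dots$, with differences of radii $2^{-i-1}(r-r')$. Then use Lemma \ref{spaces}(iii) and $\sum_i2^im^{2^i/(2n)}\le cm^{1/(2n)}$.
\end{proof}

\begin{proposition}\label{apr}
There is $\eps_1\equiv\eps_1(\data)>0$ with the following property. Suppose $1\le\ell\le5/2$, $0<\eps<\rho/4$, $0<m\le1/4$, and
\[
\int_{B_\rho\cap\{V>\ell\}}V\dx\le m,\qquad \frac{m^{1/(2n)}}\eps+[g]\le\eps_1 .
\]
Then $V\le3$ in $B_{\rho-\eps}$, and
\[
\big|B_{\rho-2\eps}\cap\{V>\ell+c\,m^{1/(2n)}/\eps+c\,\Pi_g(m)\}\big|\le m^2 .
\]
\end{proposition}

\begin{proof}
Let $Y(r):=\sup_{B_r}V$, which is finite for $r<\rho$. If $Y:=Y(r)\ge10$, apply \eqref{dg2} at the level $Y/4$, with $\Theta=4$ and measure bound $4m/Y$. For $\eps_1$ small, Young's inequality gives
\[
Y(r')\le\frac Y4+cY\Big(\frac{(m/Y)^{1/(2n)}}{r-r'}+\eps_1\Big)\le\frac Y2+\frac{cm}{(r-r')^{2n}} .
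\]
After adding $10$ to the right-hand side, this holds whatever the value of $Y(r)$. Lemma \ref{iter} on $[\rho-\eps/2,\rho-\eps/4]$ gives $Y(\rho-\eps/2)\le cm\eps^{-2n}+c\le c$.

We can now apply Lemma \ref{dg} at the level $\ell$, with $Y$ and $\Theta$ depending only on $\data$. By \eqref{dg2}, $Y(\rho-\eps)\le5/2+c\eps_1\le3$. The last assertion is \eqref{dg1}.
\end{proof}

\section{Proof of Theorem \ref{G}}\label{s7}

\subsection{A superlinear gain}

\begin{proposition}\label{gain}
There is $\mu_1\equiv\mu_1(\data)>0$ with the following property. Let $u$ be a minimizer in $B_1$ under \eqref{N}--\eqref{Nexp}. Suppose that $1\le k\le2$, $0<\mu\le\mu_1$, $[f]\le\mu_1$, and
\[
\int_{B_1\cap\{|Du|>k\}}W\dx\le\mu,\qquad |A(x,t)-A(0,t)|\le\mu^2\quad\text{for }x\in B_1,\ t\le3.
\]
Then
\[
\int_{B_{1/4}\cap\{|Du|>k_+\}}W\dx\le\mu^{1+\beta},\qquad k_+:=k+3\mu^\beta+c\,\Pi_f(\mu^{3/4}).
\]
\end{proposition}

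\begin{proof}
Put $\delta:=\mu^\beta$, $\eps:=\mu^{4\beta}$ and $m:=\mu^{3/4}$. We decrease $\mu_1$ finitely many times without comment.

\emph{Step 1: Lipschitz truncation.}
Let $\mathcal M$ be the Hardy--Littlewood maximal operator and set
\[
\cO:=B_1\cap\big\{\mathcal M(|Du|\ind_{B_1\cap\{|Du|>k\}})>1\big\}.
\]
The weak type inequality gives $|\cO|\le c\mu$. Almost everywhere in $B_1\setminus\cO$ we have $|Du|\le k$ and $\mathcal M(|Du|\ind_{B_1})\le3$. Hence $u$ is $c$-Lipschitz on $B_1\setminus\cO$, up to a null set \cite{AF}. Let $w$ be a $c$-Lipschitz extension. Then $w=u$ and $Dw=Du$ a.e.\ in $B_1\setminus\cO$, and
\begin{equation}\label{O}
\int_\cO(1+W)\dx\le c\mu .
\end{equation}

By \eqref{Nexp}, $\varrho:=ns/(n+s)$ lies in $[1,p]$. The map $u-w$ vanishes on at least half of $B_1$, so the Sobolev--Poincar\'e inequality gives
\[
\|u-w\|_{L^s(B_1)}\le c\|D(u-w)\|_{L^\varrho(\cO)}\le c\mu^{1/s+1/n}.
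\]
By \eqref{young}, \eqref{O} and H\"older's inequality,
\begin{equation}\label{uw}
\int_{B_1}(1+A)|u-w|\dx\le c\mu^{1+1/n}.
\end{equation}
Averaging over radii, we choose $\rho\in[1/2,3/4]$ such that
\begin{equation}\label{ann}
\int_{\cO\cap(B_\rho\setminus B_{\rho-2\eps})}(1+W)\dx\le c\eps\mu .
\end{equation}

\emph{Step 2: The comparison map.}
Take $\bar A$ from Lemma \ref{frozen}, so that $|A(x,t)-\bar A(t)|\le2\mu^2$ for $t\le3$. Let $g$ be a mollification of $f$ with $\|f-g\|_{L^n(B_1)}\le\mu^2$; recall that $\omega_g\le\omega_f$. Let $v$ solve \eqref{v}, and put
\[
V:=|Dv|,\qquad\Sigma:=\cA(x,Du)-\bar\cA(Dv).
\]
In $B_\rho\setminus\cO$ we have $Dw=Du$ and $|Du|\le k$. So \eqref{mono} for $\bar A$, with $\ell=k$, gives
\[
\Sigma\cdot(Dw-Dv)\ge c^{-1}\delta^2V^S\ind_{\{V>k+\delta\}}-c\mu^2(1+V).
\]
In $B_\rho\cap\cO$ we use \eqref{bar}, Young's inequality, \eqref{young} and $S\ge s$ to get
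\[
\Sigma\cdot(Dw-Dv)\ge\bar A(V)(V-c)-A\,(c+V)\ge c^{-1}V^S-c(1+W).
\]
Note that $V\le3+V^S\ind_{\{V>k+\delta\}}$ and that $\mu^2/\delta^2$ is small. Therefore, a.e.\ in $B_\rho$,
\begin{equation}\label{point}
\Sigma\cdot(Dw-Dv)\ge c^{-1}\delta^2V^S\ind_{\{V>k+\delta\}}-c\mu^2-c(1+W)\ind_\cO .
\end{equation}

Extend $w-v$ by zero outside $B_\rho$. It is admissible in \eqref{v} and in Lemma \ref{EL}(a), so
\[
\int_{B_\rho}\Sigma\cdot(Dw-Dv)\dx=\int_{B_\rho}(f-g)\cdot(w-v)\dx\le c\mu^2\int_{B_\rho}(1+V)\dx .
\]
Combining this with \eqref{point} and \eqref{O}, and absorbing as before, we find
\begin{equation}\label{vm}
\int_{B_\rho\cap\{V>k+\delta\}}V^S\dx\le c\mu\delta^{-2}\le m .
\end{equation}
We have $m^{1/(2n)}/\eps=\mu^{8\beta}$. Proposition \ref{apr} thus applies with $\ell=k+\delta$ and gives
\begin{equation}\label{vgood}
V\le3\ \text{ in }B_{\rho-\eps},\qquad |E|\le\mu^{3/2},
\end{equation}
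where $E:=B_{\rho-2\eps}\cap\{V>k'\}$ and $k':=k+2\delta+c\,\Pi_f(m)\le3$.

\emph{Step 3: Localizing the error to the annulus.}
Take $\eta\in C_c^\infty(B_{\rho-\eps};[0,1])$ with $\eta=1$ on $B_{\rho-2\eps}$ and $|D\eta|\le c/\eps$. Put $\zeta:=\eta^s$ and
\[
\varphi:=w-v+\zeta(u-w).
\]
This map is admissible in \eqref{v}, because $\bar\cA(Dv)$ is bounded on $\supp\zeta$. By Step 1 and \eqref{vm}, $\|\varphi\|_{L^{n'}}\le c$. Lemma \ref{EL}(a),(b) therefore yields
\begin{equation}\label{test}
\int_{B_\rho}\Sigma\cdot D\varphi\dx\le\int_{B_\rho}(f-g)\cdot\varphi\dx\le c\mu^2 .
\end{equation}
We split
\[
D\varphi=(1-\zeta)(Dw-Dv)+(u-w)\otimes D\zeta+\zeta(Du-Dv).
\]
By \eqref{point} and \eqref{ann}, the first term contributes at least $-c\mu^2-c\eps\mu$ to the left-hand side of \eqref{test}. By \eqref{vgood} and \eqref{uw}, the second contributes at least $-c\mu^{1+1/n}/\eps\ge-c\eps\mu$.

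On $\supp\zeta$ we have $V\le3$, so $|\bar\cA(Dv)-\cA(x,Dv)|\le2\mu^2$. By \eqref{mono},
\[
\Sigma\cdot(Du-Dv)\ge\mathcal D(x;|Du|,V)-2\mu^2(|Du|+3)\qquad\text{on }\supp\zeta .
\]
Since $B_{1/4}\subset B_{\rho-2\eps}$, we conclude that
\begin{equation}\label{D}
\int_{B_{1/4}}\mathcal D(x;|Du|,V)\dx\le c\eps\mu .
\end{equation}

\emph{Step 4: Conclusion.}
Let $k_+=k'+\delta$. On $B_{1/4}\cap\{|Du|>k_+\}\setminus E$, inequality \eqref{mono} with $\ell=k'$ gives $W\le c\delta^{-2}\mathcal D(x;|Du|,V)$. On $E$ we have $W\le c\,\mathcal D(x;|Du|,V)+c$. Indeed, $W\le c$ where $|Du|\le4$, and elsewhere \eqref{mono} applies with $\ell=3$. By \eqref{vgood} and \eqref{D},
\[
\int_{B_{1/4}\cap\{|Du|>k_+\}}W\dx\le c\eps\mu\delta^{-2}+c\mu^{3/2}\le c\mu^{1+2\beta}\le\mu^{1+\beta}.\qedhere
\]
\end{proof}

\subsection{Iteration}
We now prove Theorem \ref{G}. Put $\tau:=\beta/(1+2n/\alpha)$ and
\begin{gather*}
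\mu_j:=\mu^{(1+\tau)^j},\qquad r_j:=(\mu_j/\mu)^{2/\alpha},\qquad m_j:=r_j^n\mu_j^{3/4},\\
k_0:=1,\qquad k_{j+1}:=k_j+3\mu_j^\beta+c\,\Pi_f(m_j),
\end{gather*}
with $c$ from Proposition \ref{gain}. Then $m_{j+1}\le m_j^{1+\tau}$. For $\mu_*$ small, Lemma \ref{spaces}(iii) gives
\[
k_j\uparrow k_\infty\le1+c\mu^\beta+c[f]\le2,
\]
and also $r_{j+1}/r_j=\mu_j^{2\tau/\alpha}\le1/4$. We claim that
\begin{equation}\label{ind}
r_j^{-n}\int_{B_{r_j}\cap\{|Du|>k_j\}}W\dx\le\mu_j\qquad\text{for all }j\ge0 .
\end{equation}
For $j=0$ this is \eqref{small}. Assume it for some $j$. The map $u(r_jx)/r_j$ is a minimizer in $B_1$ for $A(r_jx,t)$ and $r_jf(r_jx)$. By \eqref{small}, the oscillation of this integrand for $t\le3$ is at most $\mu^2r_j^\alpha=\mu_j^2$. Proposition \ref{gain} and Lemma \ref{spaces}(ii) show that the left-hand side of \eqref{ind}, with index $j+1$, is at most
\[
(r_j/r_{j+1})^n\mu_j^{1+\beta}=\mu_j^{1+\beta-2n\tau/\alpha}=\mu_{j+1}.
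\]
This proves \eqref{ind}. Since $t\le KW(x,t)$ for $t\ge1$, the averages of $(|Du|-k_\infty)_+$ over $B_{r_j}$ tend to zero. Hence $|Du(0)|\le k_\infty$. \qed

\section{Proof of Theorems \ref{T1}--\ref{T3}}\label{s8}
Given $x_0\in\Omega$, $r\le1$, $k\ge1$, $\Lambda>0$ and $\xi\in\R^N$, set
\begin{equation}\label{scale}
\begin{gathered}
\tilde u(y):=\frac{u(x_0+ry)-\xi}{rk},\qquad\tilde A(y,t):=\frac{A(x_0+ry,kt)}\Lambda,\\
\tilde f(y):=\frac{rf(x_0+ry)}\Lambda .
\end{gathered}
\end{equation}
Then $\tilde u$ is a minimizer for $\tilde A$ and $\tilde f$. By Lemma \ref{spaces}, $[\tilde f]\le c\|f\|_\X/\Lambda$.

\subsection{Theorem \ref{T1}}
Fix $\bar s>s$ with $\bar s\ge n'$ and $1/p-1/\bar s<1/n$. Let $B_R\Subset\Omega$ with $R\le1$, and let $x_0\in B_{R/2}$ be a Lebesgue point of $Du$. Let $t_0\ge1$ be a number to be chosen independently of $x_0$.

\emph{Step 1: Choice of the level.}
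By \eqref{pq}, $A(x_0,t)/t^{\bar s-1}\to0$ as $t\to\infty$. So this function attains its maximum over $[t_0,\infty)$ at some point $k$. Put $\Lambda:=A(x_0,k)$. Then
\begin{equation}\label{level}
A(x_0,kt)\le\Lambda t^{\bar s-1}\ \text{ for }t\ge1,\qquad\Lambda\ge k^{p-1}/c .
\end{equation}
Comparing the values at $t_0$ and $k$ gives $t_0^{p-\bar s}\le ck^{s-\bar s}$. Hence
\begin{equation}\label{kb}
t_0\le k\le c\,t_0^{(\bar s-p)/(\bar s-s)} .
\end{equation}

\emph{Step 2: A pointwise criterion.}
We claim that there is $\eps_*\in(0,1)$, depending only on the parameters in the theorem, such that $|Du(x_0)|\le2k$ whenever some $r\le R/4$ and $\xi\in\R^N$ satisfy
\begin{equation}\label{crit}
\begin{gathered}
r^\alpha k^{q-p}\le\eps_*,\qquad \|f\|_{\X(B_R)}\le\eps_*k^{p-1},\\
r^{-n/\bar s}\|u-\xi\|_{L^{\bar s}(B_{2r}(x_0))}\le\eps_*rk .
\end{gathered}
\end{equation}
Rescale as in \eqref{scale}. By \eqref{pq} and \eqref{level},
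\[
|\tilde A(y,t)-\tilde A(0,t)|\le c\eps_*|y|^\alpha(1+t)^{q-1}\qquad\text{for }y\in B_2 .
\]
For $\eps_*$ small, this gives $\tilde A(y,1)\ge1/2$ and $\tilde A(y,t)\le2t^{\bar s-1}$ for $t\ge1$. By \eqref{low}, $\tilde A$ satisfies \eqref{N}--\eqref{Nexp} on $B_2$ with exponents $p,\bar s$ and with $K$ depending only on $p$.

Moreover $[\tilde f]\le c\eps_*$ and $\|\tilde u\|_{L^{\bar s}(B_2)}\le\eps_*$. Lemma \ref{EL}(c) and $\bar s\ge n'$ give
\[
\int_{B_1}|D\tilde u|\,\tilde A(y,|D\tilde u|)\,dy\le c\eps_* .
\]
For $\eps_*$ small, Theorem \ref{G} applies with $\mu=\mu_*$ and proves the claim.

\emph{Step 3: The case $q/p\le1+\alpha/n$.}
Take
\[
t_0:=(4/R)^{n/p}+\big(\|f\|_{\X(B_R)}/\eps_*\big)^{1/(p-1)},\qquad r:=\eps_*^{1/\alpha}k^{-p/n}.
\]
Then $r\le R/4$, and the first two conditions in \eqref{crit} hold, because $q-p\le p\alpha/n$. Let $\xi$ be the mean of $u$ over $B_{2r}(x_0)$. By the Sobolev--Poincar\'e inequality,
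\[
r^{-n/\bar s}\|u-\xi\|_{L^{\bar s}(B_{2r}(x_0))}\le cr^{1-n/p}\|Du\|_{L^p(B_R)}=c\,\eps_*^{-n/(\alpha p)}\,rk\,\|Du\|_{L^p(B_R)} .
\]
So the last condition holds when $\|Du\|_{L^p(B_R)}\le\eps_0$, for a suitable $\eps_0$. Step 2 and \eqref{kb} now give \eqref{est}. Every point of $\Omega$ is the centre of a ball with $\|Du\|_{L^p(B_R)}\le\eps_0$, so $Du\in L^\infty_\loc$.

\emph{Step 4: The case $q<p+\alpha$.}
Choose $\vartheta$ with $(q-p)/\alpha<\vartheta<1$, and then $m\ge\bar s$ with $\vartheta n/m<1-\vartheta$. Lemma \ref{EL}(d), used with $\bar s$ in place of $s$, gives $u\in L^m(B_R)$. Take $r:=k^{-\vartheta}$ and $\xi:=0$. Then
\[
r^\alpha k^{q-p}=k^{q-p-\vartheta\alpha},\qquad
\frac{r^{-n/\bar s}\|u\|_{L^{\bar s}(B_{2r}(x_0))}}{rk}\le c\|u\|_{L^m(B_R)}\,k^{\vartheta n/m-(1-\vartheta)} .
\]
Both exponents of $k$ are negative. Thus $r\le R/4$ and \eqref{crit} hold once $t_0$ is large, independently of $x_0$. Step 2 and \eqref{kb} show that $Du$ is bounded in $B_{R/2}$. \qed

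\subsection{Theorem \ref{T2}}
By \eqref{low}, we may replace $p$ by $\min\{p,2\}$ and take $\kappa=0$. Fix a ball $B\Subset\Omega$ of radius at most $1$.

\emph{Step 1: Approximation.}
For $j\in\mathbb N$, let $F^j$ and $\mathcal F^j$ be the integrand and the functional associated with the truncation $A^j$ of Section \ref{trunc}. Let $u_j$ minimize $\mathcal F^j(\cdot;B)$ in $u+W_0^{1,p}(B;\R^N)$. By Theorem \ref{T1}, $u_j$ is locally Lipschitz in $B$. Minimality gives
\[
\int_BF^j(x,|Du_j|)\dx\le\int_BF(x,|Du|)\dx+c\|f\|_{L^n(B)}\|Du_j-Du\|_{L^1(B)} .
\]
Since $t^p\le c(1+F^j(x,t))$, the left-hand side is bounded by a number $\mathcal E$ independent of $j$.

\emph{Step 2: A uniform bound.}
In this step we write $u,A,F$ for $u_j,A^j,F^j$. No constant depends on $j$. The first line of \eqref{fast} shows that, for $t,\tau\ge1$,
\begin{equation}\label{ratio}
\Big|\frac{A(y,\tau)}{A(x,t)}-1\Big|\le cA(x,t)^\sigma\big(|x-y|^\alpha+|\log(t/\tau)|\big),
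\end{equation}
provided the right-hand side is at most $1/2$. Let $d(x):=\operatorname{dist}(x,\partial(B/2))$ and
\[
Z:=\sup_{x\in B/2}d(x)^{2n}A(x,|Du(x)|)<\infty .
\]
We show that $Z$ cannot exceed a constant independent of $j$. Suppose it is large. Choose a Lebesgue point $x_0$ of $Du$ at which the quantity above is at least $Z/2$, and put
\begin{gather*}
M:=|Du(x_0)|,\qquad\Lambda:=A(x_0,M)\ge Z/2,\\
r:=\Lambda^{-1/(2n)},\qquad\delta:=\Lambda^{-2\sigma},\qquad k:=M/(1+\delta).
\end{gather*}
Then $r\le d(x_0)/2$. Consequently $A(x,|Du|)\le H\Lambda$ a.e.\ in $B_r(x_0)$, where $H:=2^{2n+1}$.

We have $k\ge1+\delta$. Otherwise \eqref{ratio} would give $\Lambda\le A(x_0,(1+\delta)^2)\le2L$. Next, $\Lambda^\sigma(r^\alpha+\delta)$ is small. So \eqref{ratio}, based at $(x_0,M)$, yields for $x\in B_r(x_0)$
\begin{equation}\label{Fk}
A\big(x,k/(1+\delta)\big)\ge\Lambda/2,\qquad\text{and hence}\qquad F(x,k)\ge\Lambda\delta/2 .
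\end{equation}

Define $b>M$ by $A(x_0,b)=2H\Lambda$. By \eqref{low} and \eqref{Fk}, $b\le ck$. For $1\le t\le b$ and $x\in B_r(x_0)$, \eqref{ratio} gives
\begin{equation}\label{osc}
|A(x,t)/A(x_0,t)-1|\le c\Lambda^\sigma|x-x_0|^\alpha<1/2 .
\end{equation}
In particular $A(x,b)>H\Lambda$, so $|Du|<b$ a.e.\ in $B_r(x_0)$. By Lemma \ref{EL}(a), $u$ is a Lipschitz solution there of the Euler--Lagrange system for the further truncation $A^b$. By convexity it is a minimizer for $A^b$.

Rescale as in \eqref{scale}, with $A^b$ in place of $A$. By \eqref{Fk} and \eqref{osc},
\[
\tfrac12t^{p-1}\le\tilde A(y,t)\le3Ht^{p-1}\qquad\text{for }y\in B_1,\ t\ge1 .
\]
Thus \eqref{N}--\eqref{Nexp} hold with $s=\max\{p,n'\}$ and $K=3H$. By \eqref{osc} and the second line of \eqref{fast},
\[
|\tilde A(y,t)-\tilde A(0,t)|\le c\Lambda^{\sigma-\alpha/(2n)}|y|^\alpha\qquad\text{for }t\le3 .
\]
Since $|D\tilde u|\le c$, \eqref{Fk} gives
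\[
\int_{B_1\cap\{|D\tilde u|>1\}}|D\tilde u|\,\tilde A(y,|D\tilde u|)\,dy\le\frac{c\,\mathcal E}{r^n\Lambda\delta}=c\,\mathcal E\Lambda^{2\sigma-1/2}.
\]
For large $\Lambda$, therefore, \eqref{small} holds with $\mu:=\Lambda^{-\alpha/(8n)}$. As $|D\tilde u(0)|=1+\delta$, Theorem \ref{G} gives
\[
\Lambda^{-2\sigma}\le c\Lambda^{-\alpha/(256n^2)}+c\|f\|_{\X(B)}\Lambda^{-1}.
\]
This is false for large $\Lambda$, because $2\sigma<\alpha/(256n^2)$. Hence $Z$ is bounded, and by \eqref{low} so is $\|Du_j\|_{L^\infty(B/4)}$.

\emph{Step 3: Passage to the limit.}
Along a subsequence, $u_j\rightharpoonup\hat u$ in $W^{1,p}(B)$. The limit belongs to $u+W^{1,p}_0(B;\R^N)$ and is Lipschitz in $B/4$. For fixed $i$, lower semicontinuity and minimality give
\[
\mathcal F^i(\hat u;B)\le\liminf_j\mathcal F^j(u_j;B)\le\mathcal F(u;B).
\]
By monotone convergence, $\hat u$ is also a minimizer of $\mathcal F(\cdot;B)$. Comparing with $(u+\hat u)/2$, we see that for a.e.\ $x$ the map $z\mapsto F(x,|z|)$ is affine on the segment joining $Du(x)$ and $D\hat u(x)$. Hence $\cA(x,Du)=\cA(x,D\hat u)$ a.e. Since $A(x,\cdot)$ is strictly increasing on $[1,\infty)$, we get $Du=D\hat u$ a.e.\ on $\{|Du|>1\}$. Thus $Du$ is bounded in $B/4$. \qed

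\subsection{Theorem \ref{T3}}
Subtracting the value of the integrand at $t=0$ does not change the minimizers. With $\ell_i:=\log\mathbf e_i$, we have
\[
\ell_0=\mathfrak c_0t^{p_0},\qquad\ell_{i+1}=\mathfrak c_{i+1}e^{p_{i+1}\ell_i},\qquad A=\mathfrak c\,\mathfrak c_0\,p_0\,t^{p_0-1}e^{\ell_k}\prod_{i=1}^kp_i\ell_i .
\]
So \eqref{A} holds with $p=\min p_0$ and $\kappa=0$. Regard $A$ as a function of $t$ and of the parameters $(\mathfrak c,\mathfrak c_i,p_i)$, which range in a compact box. For $t\le1$ it is uniformly Lipschitz in the parameters, since $t^{p_0-1}|\log t|$ is bounded.

Let $t\ge1$, and let $\partial$ denote the derivative with respect to $\log t$ or to one of the parameters. Then
\begin{gather*}
|\partial\ell_0|\le c(1+\ell_0)^2,\qquad(1+\ell_i)^2\le c\,\ell_{i+1},\\
|\partial\ell_{i+1}|\le c\,\ell_{i+1}(1+\ell_i+|\partial\ell_i|).
\end{gather*}
By induction $|\partial\ell_i|\le c(1+\ell_i)^2$. Since $\ell_i\ge1/c$ and $A\ge e^{\ell_k}/c$, we obtain
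\[
|\partial\log A|\le c(1+\ell_k)^2\le c(\sigma)A^\sigma\qquad\text{for every }\sigma>0 .
\]
Thus $A^{-\sigma}$ is Lipschitz in $\log t$ and in the parameters. This gives \eqref{fast} for every $\sigma>0$, and Theorem \ref{T2} applies. \qed

\section{Justification of the Euler--Lagrange system}\label{s9}
Here we prove Lemma \ref{EL}. The use of a power of a cut-off function as a convexity weight is standard; see \cite{CMM}. Note first that $u\in W^{1,p}_\loc\subset L^s_\loc$.

Call a compactly supported $\varphi\in W^{1,1}(U;\R^N)$ \emph{admissible} if $F(\cdot,|Du-\tau_0D\varphi|)\in L^1_\loc$ for some $\tau_0>0$. For such $\varphi$, the quotients
\[
\tau^{-1}\big[F(x,|Du|)-F(x,|Du-\tau D\varphi|)\big],\qquad 0<\tau\le\tau_0,
\]
are integrable and increase to $\cA\cdot D\varphi$ as $\tau\downarrow0$. By minimality their integrals are at most $\int f\cdot\varphi\dx$. Monotone convergence gives
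\begin{equation}\label{vi}
\cA\cdot D\varphi\in L^1,\qquad\int\cA\cdot D\varphi\dx\le\int f\cdot\varphi\dx .
\end{equation}

For $\gamma\ge0$ and $\ell\ge1$, let $h:=(1+\min\{|u|,\ell\})^\gamma$ and $\varphi:=\zeta hu$. We have $D(hu)=Q\,Du$, where $Q$ is a symmetric $N\times N$ matrix with $hI\le Q\le(1+\gamma)hI$. With $\tau_0:=(1+\gamma)^{-1}(1+\ell)^{-\gamma}$, on $\{\eta>0\}$ we get
\[
|Du-\tau_0D\varphi|\le(1-\tau_0\zeta)|Du|+\tau_0\zeta\,\frac{sh|u||D\eta|}\eta .
\]
By convexity, \eqref{N} and $\zeta=\eta^s$,
\[
F(x,|Du-\tau_0D\varphi|)\le F(x,|Du|)+C(1+|u|^s),
\]
where $C$ may depend on $\eta,\gamma,\ell$. So $\varphi$ is admissible. By \eqref{young} with $y=s|u||D\eta|/\eta$,
\[
\cA\cdot D\varphi\ge\zeta hW-hA|u||D\zeta|\ge\tfrac12\zeta hW-ch\big(|u||D\eta|+|u|^s|D\eta|^s\big).
\]
Hence \eqref{vi} gives
\begin{equation}\label{moser}
\int\zeta hW\dx\le c\int h\big(|u||D\eta|+|u|^s|D\eta|^s+\zeta|f||u|\big)\dx<\infty .
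\end{equation}
The case $\gamma=0$, where $h=1$ and $\tau_0=1$, proves (b), (c) and $W\in L^1_\loc$. By \eqref{young}, $\cA\in L^{s'}_\loc$.

For (a), choose $\eta=1$ near $\supp\psi$ and let $\varphi:=\eps\zeta u\pm\psi$ with $\eps\in(0,1)$. Then
\[
Du-D\varphi=(1-\eps)Du+\eps\big[Du-D(\zeta u)\mp D\psi/\eps\big].
\]
The bracket equals $\mp D\psi/\eps$ on $\supp\psi$ and $Du-D(\zeta u)$ elsewhere. So it has locally finite energy, and $\varphi$ is admissible. Letting $\eps\to0$ in \eqref{vi} proves (a).

For (d) we may assume $p<n$. Sobolev's inequality gives
\[
\int\zeta h|f||u|\dx\le c\|f\|_{L^n}\int h\big[(1+\gamma)\zeta|Du|+|u||D\zeta|\big]\dx .
\]
Since $|Du|\le\eps W+c(\eps)$, the gradient term can be absorbed in \eqref{moser}. Letting $\ell\to\infty$, we obtain
\[
\int\zeta(1+|u|)^\gamma|Du|^p\dx\le C\int_{\supp\eta}(1+|u|)^{\gamma+s}\dx,
\]
with $C$ depending on $\data$, $\gamma$, $\eta$ and $\|f\|_{L^n}$. So $u\in L^{\gamma+s}_\loc$ implies $(1+|u|)^{1+\gamma/p}\in W^{1,p}_\loc$, and therefore $u\in L_\loc^{(p+\gamma)n/(n-p)}$. The exponent has increased by at least $np/(n-p)-s>0$. Iterating from $\gamma=0$ proves (d). \qed

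\begin{thebibliography}{99}

\bibitem{AF} E. Acerbi \& N. Fusco, Semicontinuity problems in the calculus of variations, \emph{Arch. Ration. Mech. Anal.} \textbf{86} (1984), 125--145.

\bibitem{BDS} A. Kh. Balci, L. Diening \& M. Surnachev, New examples on Lavrentiev gap using fractals, \emph{Calc. Var. PDE} \textbf{59}:180 (2020).

\bibitem{BCM} P. Baroni, M. Colombo \& G. Mingione, Regularity for general functionals with double phase, \emph{Calc. Var. PDE} \textbf{57}:62 (2018).

\bibitem{BM} L. Beck \& G. Mingione, Lipschitz bounds and nonuniform ellipticity, \emph{Comm. Pure Appl. Math.} \textbf{73} (2020), 944--1034.

\bibitem{Ci} A. Cianchi, Maximizing the $L^\infty$-norm of the gradient of solutions to the Poisson equation, \emph{J. Geom. Anal.} \textbf{2} (1992), 499--515.

\bibitem{CM} A. Cianchi \& V. G. Maz'ya, Global boundedness of the gradient for a class of nonlinear elliptic systems, \emph{Arch. Ration. Mech. Anal.} \textbf{212} (2014), 129--177.

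\bibitem{CoM} M. Colombo \& G. Mingione, Bounded minimisers of double phase variational integrals, \emph{Arch. Ration. Mech. Anal.} \textbf{218} (2015), 219--273.

\bibitem{CMM} G. Cupini, P. Marcellini \& E. Mascolo, Local boundedness of minimizers with limit growth conditions, \emph{J. Optim. Theory Appl.} \textbf{166} (2015), 1--22.

\bibitem{DDH} C. De Filippis, F. De Filippis \& P. H\"ast\"o, Intrinsic Schauder estimates at nearly linear growth, arXiv:2606.01359.

\bibitem{DM} C. De Filippis \& G. Mingione, Lipschitz bounds and nonautonomous integrals, \emph{Arch. Ration. Mech. Anal.} \textbf{242} (2021), 973--1057; arXiv:2007.07469.

\bibitem{DM23} C. De Filippis \& G. Mingione, Nonuniformly elliptic Schauder theory, \emph{Invent. Math.} \textbf{234} (2023), 1109--1196.

\bibitem{DM25} C. De Filippis \& G. Mingione, The sharp growth rate in nonuniformly elliptic Schauder theory, \emph{Duke Math. J.} \textbf{174} (2025); arXiv:2401.07160.

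\bibitem{EMM} M. Eleuteri, P. Marcellini \& E. Mascolo, Lipschitz estimates for systems with ellipticity conditions at infinity, \emph{Ann. Mat. Pura Appl.} \textbf{195} (2016), 1575--1603.

\bibitem{EMMP} M. Eleuteri, P. Marcellini, E. Mascolo \& A. Passarelli di Napoli, On the interplay between $(p,q)$-growth and $x$-dependence of the energy integrand: a limit case, arXiv:2602.12033.

\bibitem{EP} M. Eleuteri \& A. Passarelli di Napoli, On the interplay between the anisotropy and the regularity of the coefficients in non autonomous problems, arXiv:2611.27877.

\bibitem{ELM} L. Esposito, F. Leonetti \& G. Mingione, Sharp regularity for functionals with $(p,q)$ growth, \emph{J. Differential Equations} \textbf{204} (2004), 5--55.

\bibitem{FM} I. Fonseca \& J. Mal\'y, Relaxation of multiple integrals below the growth exponent, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{14} (1997), 309--338.

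\bibitem{FMM} I. Fonseca, J. Mal\'y \& G. Mingione, Scalar minimizers with fractal singular sets, \emph{Arch. Ration. Mech. Anal.} \textbf{172} (2004), 295--307.

\bibitem{Gi} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem{HO} P. H\"ast\"o \& J. Ok, Maximal regularity for local minimizers of non-autonomous functionals, \emph{J. Eur. Math. Soc.} \textbf{24} (2022), 1285--1334.

\bibitem{KM} T. Kuusi \& G. Mingione, A nonlinear Stein theorem, \emph{Calc. Var. PDE} \textbf{51} (2014), 45--86.

\bibitem{Ok} J. Ok, Regularity of elliptic systems with Uhlenbeck structure, arXiv:2611.08635.

\end{thebibliography}
\end{document}
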